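\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\title{No Infinite Spin: Convergence of $N$-Body Collisions\\ Under the {\L}ojasiewicz Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When bodies of the Newtonian $N$-body problem collide, their configuration, rescaled to unit size, approaches the set of central configurations. The infinite spin problem asks whether it converges to a single one. Recent answers assume that the limiting central configurations are isolated up to rotation. We solve the problem without that assumption. For all positive masses, in every dimension, and for total and partial collisions alike, the rescaled configuration has finite length and converges to one central configuration. This holds for the pair potential $r^{-\alpha}$ with any $\alpha>0$ other than $2$, where it is false, and for the logarithmic potential. We prove the corresponding result for parabolic escapes and give rates in terms of the {\L}ojasiewicz exponent. The proof treats the rescaled motion as a non-descent gradient method and follows the analysis that Li, Milzarek, and Qiu developed for random reshuffling. The step size is the reciprocal of the squared rescaled radial speed, and the error terms come from the bodies that do not take part in the collision.
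\end{abstract}

\noindent\textbf{Key words.} $N$-body problem, infinite spin, central configurations, {\L}ojasiewicz inequality, convergence rates

\smallskip
\noindent\textbf{AMS subject classifications.} 70F10, 70F15, 70F16, 34D05

\section{Introduction}
We study $N\ge2$ point masses $m_i>0$ at positions $q_i\in\R^d$, $d\ge1$, that move according to
\begin{equation}\label{eq:nbody}
m_i\ddot q_i=\frac{\partial V}{\partial q_i},\qquad V(q)=\sum_{i<j}m_im_j\,\varphi(|q_i-q_j|),\qquad
\varphi(r)=\begin{cases}r^{-\alpha}&\text{if }\alpha>0,\\ -\log r&\text{if }\alpha=0.\end{cases}
\end{equation}
Newtonian gravity is the case $\alpha=1$. The case $\alpha=0$ is gravity with the Green function of the plane. Our subject is the shape that a group of bodies takes as it collapses to a point or drifts apart with vanishing speed.

\subsection{The Infinite Spin Problem}\label{sec:problem}
A solution of \eqref{eq:nbody} on $[0,T)$, $T<\infty$, \emph{ends in a collision} if every $q_i(t)$ has a limit $q_i^*$ as $t\to T$ and two of these limits coincide. A \emph{cluster} is a maximal set of bodies with the same limit.

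Let $\mathcal C$ be a set of at least two bodies, with center of mass $c$. Its relative configuration $x=(q_i-c)_{i\in\mathcal C}$ lies in the Euclidean space
\[
E=\Big\{x\in(\R^d)^{\mathcal C}:\ \sum m_ix_i=0\Big\},\qquad \ip{x}{x'}=\sum m_i\,x_i\cdot x_i' .
\]
Norms and gradients on $E$ refer to this inner product. Let $U(x)$ be the part of $V$ that comes from pairs inside $\mathcal C$. The \emph{size} of $x$ is $r=|x|$, and its \emph{normalized configuration} is $s=x/r$. The latter lies in the open subset $\Omega$ of the unit sphere on which the $s_i$ are distinct. We write $W$ for the restriction of $U$ to $\Omega$, and $\nabla W$ for its gradient along the sphere. A \emph{central configuration} is a positive multiple of a critical point of $W$.

Since $W$ is invariant under rotations, its critical points come in continuous families when $d\ge2$. A curve can approach such a family without converging. The \emph{infinite spin problem}, or Painlev\'e--Wintner problem, asks whether the normalized configuration of a colliding cluster can do so, by rotating forever or by wandering among different central configurations; see \cite{Wintner,MM}.

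\textbf{Motivations.} The question is whether colliding bodies arrive along definite directions. It also decides whether the motion has a leading asymptotic term at all, since the classical theory gives only the size $r\sim\lambda(T-t)^{2/3}$. The same difficulty occurs as $t\to\infty$. There the expansion $q_i=A_it+O(t^{2/3})$ of Marchal and Saari \cite{MS} leaves open whether the term of order $t^{2/3}$ has a coefficient.

\subsection{Main Contributions}
Following the terminology of \cite{AMA,LMQ}, we speak of \emph{strong limit-point convergence} when the whole curve $s$ converges to one critical point of $W$. We prove it with no hypothesis on the set of central configurations. Put $\gamma=2/(2+\alpha)$.
\begin{enumerate}
\item \emph{Collisions} (Theorem~\ref{thm:collision}). Let $\alpha\ge0$, $\alpha\ne2$. The normalized configuration of every colliding cluster has finite length and converges to a central configuration. For $\alpha>0$ this gives
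\[
q_i(t)=q_i^*+(T-t)^{\gamma}\,(b_i+o(1)),
\]
where $b$ is a fixed central configuration of the cluster. For $\alpha=2$ the statement is false.
\item \emph{Escapes} (Theorem~\ref{thm:escape}). The same convergence holds for parabolic clusters when $\alpha>0$, $\alpha\neq2$. In particular, every Newtonian solution in $\R^3$ whose mutual distances all tend to infinity satisfies $q_i(t)=A_it+B_it^{2/3}+o(t^{2/3})$ (Corollary~\ref{cor:expansive}).
\item \emph{Rates} (Theorem~\ref{thm:rate}). Let $\theta$ be a {\L}ojasiewicz exponent of $W$ at the limit. For collisions with $\alpha>0$, the distance from $s$ to its limit is bounded by a positive power of $T-t$ if $\theta=\frac12$. It is $O(|\log(T-t)|^{-(1-\theta)/(2\theta-1)})$ if $\theta>\frac12$. For $\alpha=0$ both rates are slower by one logarithm.
\end{enumerate}

The method is that of \cite{LMQ}, which concerns an optimization algorithm and does not consider mechanics. That paper starts from a descent inequality with step sizes and error terms. It adds the sum of all future errors to the objective, which makes the objective monotone. It then applies the {\L}ojasiewicz inequality, with absolute values, to the original objective alone. We find the same structure in \eqref{eq:nbody} when $|\log r|$ is used as time. The step size is $1/(r^\alpha\dot r^2)$. It tends to a positive constant if $\alpha>0$, and it diminishes like the harmonic sequence if $\alpha=0$.

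\subsection{Connections to Previous Works}
$\bullet$ \textbf{Collisions and infinite spin.}
That a Newtonian collision approaches the \emph{set} of central configurations goes back to Sundman and Chazy; see \cite{Chazy,Wintner}, and Sperling \cite{Sperling} for partial collisions. Ferrario and Terracini \cite{FT} treat $0<\alpha<2$, and Barutello, Ferrario, and Terracini \cite{BFT} give asymptotic estimates for logarithmic potentials. Proposition~\ref{prop:weak} and the first case in the proof of Theorem~\ref{thm:collision} are versions of these classical arguments, included to keep the paper self-contained. Our variables are a variant of McGehee's \cite{McGehee}.

Chazy \cite{Chazy} excluded spin for nondegenerate limits, and Yu \cite{Yu} did so for certain degenerate ones. General solutions have been claimed, for example in \cite{Saari}, but the recent literature does not regard them as complete \cite{MM}. The closest work is by Moeckel and Montgomery \cite{MM}, who brought the {\L}ojasiewicz inequality to the problem. They exclude spin for planar total collisions whose limit is isolated up to rotation. Their method has been extended to planar partial collisions \cite{GSZ}, to planar parabolic and collision solutions \cite{WY}, and to spatial total collisions \cite{PZ}. To our knowledge, all of these extensions keep the isolation hypothesis. That hypothesis is a form of the finiteness question in Smale's sixth problem \cite{Smale}.

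These works factor out the rotations and study a center manifold at an equilibrium of the reduced flow. We do neither. Hence we do not need to know in advance that the shape converges, and limits with a nontrivial rotational stabilizer, such as collinear configurations in space, need no separate treatment.

$\bullet$ \textbf{The {\L}ojasiewicz inequality with errors.}
The gradient inequality is due to {\L}ojasiewicz \cite{Loj}. Haraux and Jendoubi \cite{HJ} applied it to damped second-order systems by adding a small cross term to the energy, and we borrow this device. Tail integrals of a decaying source were used for asymptotically autonomous equations by Huang and Tak\'a\v{c} \cite{HT} and by Chill and Jendoubi \cite{CJ}. The form of the argument used here, which accommodates errors and diminishing step sizes together, follows \cite[Section~3]{LMQ}.

\section{Preliminaries and Assumptions}
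\subsection{The {\L}ojasiewicz Inequality}
The function $W$ is real analytic on $\Omega$, and it tends to $+\infty$ at the boundary of $\Omega$. Its sublevel sets are therefore compact and it attains a minimum, which is positive if $\alpha>0$. Section~\ref{sec:analysis} uses no other property of $W$.

\begin{theorem}[{\L}ojasiewicz \cite{Loj}]\label{thm:loj}
Let $W$ be a real analytic function on an analytic Riemannian manifold. Every point $\bar s$ has a neighborhood on which
$|W(s)-W(\bar s)|^\theta\le C|\nabla W(s)|$,
for some $\theta\in[\frac12,1)$ and $C>0$.
\end{theorem}

We call any such $\theta$ a \emph{{\L}ojasiewicz exponent} at $\bar s$. The following uniform version is standard and is proved in Appendix~\ref{app:uniform}.

\begin{lemma}\label{lem:uniform}
Let $K\subset\Omega$ be compact and $W_*\in\R$. There are $\theta\in[\frac12,1)$ and $C,\eta>0$ such that
\begin{equation}\label{eq:loj}
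|W(s)-W_*|^\theta\le C|\nabla W(s)|\qquad\text{for all }s\in K\text{ with }|W(s)-W_*|<\eta .
\end{equation}
\end{lemma}

\subsection{Assumptions}
Let $f_i$ be the acceleration of body $i\in\mathcal C$ caused by the bodies outside $\mathcal C$, and let $\bar f$ be the mass-weighted mean of the $f_i$. Then $\ddot c=\bar f$ and
\begin{equation}\label{eq:pert}
\ddot x=\nabla U(x)+P(t),
\end{equation}
with $P_i=f_i-\bar f$. Until Section~\ref{sec:appl}, $x$ is any collision-free solution of \eqref{eq:pert} on an interval $[t_0,T)$, $T\le\infty$, with a continuous forcing $P$ taking values in $E$.

Put $M=\sum m_im_j$, the sum running over the unordered pairs in $\mathcal C$. Then $U(x)=r^{-\alpha}W(s)$ if $\alpha>0$, and $U(x)=W(s)-M\log r$ if $\alpha=0$. The internal energy $h=\frac12|\dot x|^2-U(x)$ satisfies $\dot h=\ip{\dot x}{P}$. Homogeneity gives the Lagrange--Jacobi identity
\begin{equation}\label{eq:LJ}
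\frac12\frac{d^2}{dt^2}r^2=\ip{x}{P}+
\begin{cases}
(2-\alpha)U+2h=(1-\frac\alpha2)|\dot x|^2+\alpha h&\text{if }\alpha>0,\\
|\dot x|^2-M&\text{if }\alpha=0.
\end{cases}
\end{equation}

\begin{assumption}\label{ass}
We have $\alpha\ge0$ and $\alpha\ne2$, and there are $\sigma\in\{-1,1\}$ and $\delta>0$ such that the following conditions hold, where
\[
\rho=\sigma\log r,\qquad \kappa=r^\alpha\dot r^2,\qquad \mu=\sigma\Big(1-\frac\alpha2\Big)\ne0 .
\]
\begin{enumerate}[label=\textup{(A.\arabic*)},itemsep=0pt]
\item $\sigma\dot r>0$ on $[t_0,T)$, and $\rho\to\infty$ as $t\to T$.
\item $r^{1+\alpha}|P|=O(e^{-\delta\rho})$.
\item If $\alpha>0$, then $r^\alpha h=O(e^{-\delta\rho})$. If moreover $\mu>0$, then $\liminf\kappa<\infty$.
\item If $\alpha=0$, then $\sigma=-1$ and $h$ has a finite limit.
\end{enumerate}
\end{assumption}

The sign $\sigma=-1$ describes a collapse and $\sigma=1$ an escape. These conditions will be \emph{proved} for the motions in Section~\ref{sec:appl}. They say nothing about $s$; in particular, they do not require $s$ to stay away from the boundary of $\Omega$.

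\section{Convergence Analysis}\label{sec:analysis}
Assumption~\ref{ass} is in force throughout this section. By (A.1) we may use $\rho$ as the independent variable, and a prime denotes $d/d\rho$. Positive constants $c,C$ may depend on the solution and may change from line to line.

\subsection{Weak Convergence Results}
Let $p=s'$, and let $Dp=p'+|p|^2s$ be the part of $p'$ tangent to the sphere. Put $\xi=r^{1+\alpha}P$ and let $\xi^\top$ be its tangential part. Define
\[
\cE=\tfrac12\kappa|p|^2-W(s).
\]

\begin{lemma}\label{lem:eqs}
We have $\dot x=|\dot r|(\sigma s+p)$ and
\begin{gather}
\kappa Dp+\big(\mu\kappa+\tfrac12\kappa'\big)p=\nabla W(s)+\xi^\top,\label{eq:shape}\\
\cE'=-\mu\kappa|p|^2+\ip{\xi}{p}.\label{eq:energy}
\end{gather}
In addition,
\begin{align}
\cE&=r^\alpha h-\tfrac12\kappa, & \tfrac12\kappa'&=\mu\kappa|p|^2+\sigma\big(\alpha r^\alpha h+\ip{\xi}{s}\big) &&\text{if }\alpha>0,\label{eq:pos}\\
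\cE&=M\rho+h-\tfrac12\kappa, & \tfrac12\kappa'&=M-\kappa|p|^2-\ip{\xi}{s} &&\text{if }\alpha=0.\label{eq:log}
\end{align}
\end{lemma}

\begin{proof}
Since $d\rho/dt=|\dot r|/r$, differentiating $x=rs$ gives the formula for $\dot x$. It follows that $r^\alpha|\dot x|^2=\kappa(1+|p|^2)$, which yields both expressions for $\cE$.

From $|\dot r|=r^{-\alpha/2}\sqrt\kappa$ we get $(\log|\dot r|)'=\kappa'/(2\kappa)-\sigma\alpha/2$. Differentiating $\dot x$ therefore gives
\[
r^{1+\alpha}\ddot x=\Big(\frac{\kappa'}2-\frac{\sigma\alpha\kappa}{2}\Big)(\sigma s+p)+\kappa\big(\sigma p+Dp-|p|^2s\big).
\]
By \eqref{eq:pert}, this equals $\nabla W-\alpha Ws+\xi$ if $\alpha>0$, and $\nabla W-Ms+\xi$ if $\alpha=0$. The tangential part is \eqref{eq:shape}. Its inner product with $p$ gives \eqref{eq:energy}.

For $\alpha=0$ we have $\sigma=-1$, and the radial part is the second equation in \eqref{eq:log}. For $\alpha>0$ the radial part reads
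\[
\tfrac12\sigma\kappa'-\tfrac12\alpha\kappa-\kappa|p|^2=-\alpha W+\ip{\xi}{s}.
\]
Substituting $W=\frac12\kappa(1+|p|^2)-r^\alpha h$ gives the second equation in \eqref{eq:pos}.
\end{proof}

Equation \eqref{eq:shape} is a second-order gradient system. Its friction coefficient $\mu$ is negative for Newtonian collisions, but only $\mu\neq0$ will matter. We first show that the values of $W$ converge.

\begin{proposition}\label{prop:weak}
There is $W_*\in\R$ such that, as $\rho\to\infty$,
\[
W(s)\to W_*,\qquad \kappa|p|^2\to0,\qquad \kappa'/\kappa\to0 .
\]
Moreover, $\kappa\to2W_*>0$ if $\alpha>0$, and $\kappa=2M\rho+O(1)$ if $\alpha=0$. In particular, $p\to0$ and $s$ stays in a compact subset of $\Omega$.
\end{proposition}

\begin{proof}
We first show that $\cE$ converges, that $\kappa$ is bounded away from zero, and that
\begin{equation}\label{eq:L2}
\int^\infty\kappa|p|^2\,d\rho<\infty .
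\end{equation}

\textbf{Case 1:} $\alpha>0$. By (A.2), (A.3), and \eqref{eq:pos}, $\kappa'$ equals $2\mu\kappa|p|^2$ plus an integrable function. If $\mu<0$, we use $\kappa>0$. If $\mu>0$, we use $\liminf\kappa<\infty$. In both cases \eqref{eq:L2} holds and $\kappa$ has a finite limit $\kappa_*$. Hence $\cE\to-\kappa_*/2$. Furthermore,
\[
\kappa|p|^2=2(\cE+W)\ge2\min W-\kappa_*+o(1),
\]
so \eqref{eq:L2} forces $\kappa_*\ge2\min W>0$.

\textbf{Case 2:} $\alpha=0$. Put $F=M\rho-\kappa/2$, so that $\cE=F+h$. By \eqref{eq:log},
\[
F'=\kappa|p|^2+\ip{\xi}{s}=2(F+h+W)+\ip{\xi}{s}\ge2F-C_0
\]
for some constant $C_0$. If $F$ ever exceeded $C_0/2$, it would grow exponentially, which contradicts $F<M\rho$. So $F$ is bounded above. Since $F'$ equals $\kappa|p|^2$ plus an integrable function, \eqref{eq:L2} holds and $F$ converges. Thus $\cE$ converges and $\kappa=2M\rho+O(1)$.

In both cases put $W_*=-\lim\cE$. Then
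\begin{equation}\label{eq:Wgap}
W(s)-W_*=\tfrac12\kappa|p|^2+o(1),
\end{equation}
and \eqref{eq:L2} gives $\liminf W(s)=W_*$. Suppose that $\limsup W(s)>W_*+2\eta$ for some $\eta>0$. Then there are disjoint intervals $I_j$, tending to infinity, on which $W(s)-W_*$ passes from $\eta$ to $2\eta$ without leaving $[\eta,2\eta]$. On these intervals $s$ lies in a fixed compact sublevel set, so $|\nabla W(s)|\le C$. For large $j$, \eqref{eq:Wgap} gives $\kappa|p|^2\ge\eta$ on $I_j$, and hence $|p|\le\kappa|p|^2/\sqrt{\eta\kappa}\le C\kappa|p|^2$. Consequently,
\[
\eta\le C\int_{I_j}|p|\,d\rho\le C\int_{I_j}\kappa|p|^2\,d\rho\to0,
\]
a contradiction. Thus $W(s)\to W_*$, and \eqref{eq:Wgap} gives $\kappa|p|^2\to0$.

Finally, $\kappa'\to0$ by \eqref{eq:pos} if $\alpha>0$, and $\kappa'\to2M$ by \eqref{eq:log} if $\alpha=0$. In both cases $\kappa'/\kappa\to0$.
\end{proof}

\subsection{Strong Limit-Point Convergence Under the {\L}ojasiewicz Inequality}
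We introduce the \emph{step size} $a$, a rescaled velocity $y$, and a measure $g$ of non-stationarity:
\[
a=1/\kappa,\qquad y=\kappa p,\qquad g=|y|+|\nabla W(s)| .
\]
By Proposition~\ref{prop:weak}, $a$ is bounded and $\int^\infty a\,d\rho=\infty$. The speed of $s$ satisfies $|p|=a|y|\le ag$.

The dissipation in \eqref{eq:energy} controls $y$ but not $\nabla W$. The cross term of \cite{HJ} supplies the missing part and leads to an approximate descent inequality of the kind used in \cite{LMQ}.

\begin{lemma}\label{lem:descent}
There are $\varepsilon\in(0,1]$ and $c_1>0$ such that $H=\sgn(\mu)\,\cE-\varepsilon\ip{p}{\nabla W(s)}$ satisfies
\begin{equation}\label{eq:descent}
H'\le-c_1\,a\,g^2+\frac{a|\xi|^2}{4c_1}\qquad\text{for all large }\rho .
\end{equation}
\end{lemma}

\begin{proof}
Put $\omega=\mu+\kappa'/(2\kappa)$. Equation \eqref{eq:shape} reads $Dp=a(\nabla W+\xi^\top)-\omega p$. Denoting the Hessian on the sphere by $\nabla^2W$, we obtain
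\[
\ip{p}{\nabla W}'=a|\nabla W|^2+a\ip{\xi}{\nabla W}-\omega\ip{p}{\nabla W}+\nabla^2W(p,p).
\]
Combining this with \eqref{eq:energy} and $p=ay$ gives
\[
\frac{H'}a=-|\mu||y|^2-\varepsilon|\nabla W|^2+\varepsilon\omega\ip{y}{\nabla W}-\varepsilon a\nabla^2W(y,y)+\ip{\xi}{\sgn(\mu)y-\varepsilon\nabla W}.
\]
By Proposition~\ref{prop:weak}, there is $B>0$ with $|\omega|\le B$ and $a\|\nabla^2W(s)\|\le B$ for large $\rho$. We use $B|y||\nabla W|\le\frac12B^2|y|^2+\frac12|\nabla W|^2$ and choose $\varepsilon=\min\{1,|\mu|/(B^2+2B)\}$. This yields
\[
\frac{H'}a\le-\frac{|\mu|}2|y|^2-\frac\varepsilon2|\nabla W|^2+|\xi|g\le-2c_1g^2+|\xi|g,\qquad c_1=\tfrac18\min\{|\mu|,\varepsilon\}.
\]
The claim follows from $|\xi|g\le c_1g^2+|\xi|^2/(4c_1)$.
\end{proof}

The function $H$ need not decrease, and $W(s)-W_*$ may change sign. As in \cite{LMQ}, accumulating the errors deals with the first difficulty, and the absolute value in \eqref{eq:loj} deals with the second.

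\begin{theorem}\label{thm:length}
Under Assumption~\ref{ass}, $\int^\infty|s'|\,d\rho<\infty$, and $s$ converges to a critical point $s_*\in\Omega$ of $W$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:weak}, $H$ converges to $H_*=-\sgn(\mu)W_*$. Define
\[
u(\rho)=\frac1{4c_1}\int_\rho^\infty a|\xi|^2,\qquad \Phi=H-H_*+u .
\]
Condition (A.2) gives $u=O(e^{-2\delta\rho})$. By \eqref{eq:descent},
\begin{equation}\label{eq:mono}
\Phi'\le-c_1ag^2
\end{equation}
for large $\rho$. Since $\Phi\to0$, it follows that $\Phi\ge0$ for large $\rho$.

Next we separate $W$ from the other terms in $\Phi$. Put $z=\frac12\kappa|p|^2+|p||\nabla W|$, so that
\[
\Phi\le|W(s)-W_*|+z+u .
\]
We have $z\to0$ and $z\le ag^2$. Apply Lemma~\ref{lem:uniform} to a compact set containing the curve $s$, and let $\theta$ be the resulting exponent. Since $\theta\ge\frac12$, we have $z^\theta\le z^{1/2}\le Cg$ for large $\rho$. Subadditivity of $v\mapsto v^\theta$ and \eqref{eq:loj} now give
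\begin{equation}\label{eq:split}
\Phi^\theta\le C\,(g+u^\theta).
\end{equation}
Wherever $\Phi>0$, \eqref{eq:mono} and \eqref{eq:split} imply
\[
-\big(\Phi^{1-\theta}\big)'\ge c\,\frac{ag^2}{g+u^\theta}\ge c\,a\,(g-u^\theta).
\]
If $\Phi$ vanishes at some point, then $\Phi$ and $g$ vanish from that point on, by \eqref{eq:mono}. In either case, integration yields
\begin{equation}\label{eq:tail}
\int_\rho^\infty ag\le C\,\Phi(\rho)^{1-\theta}+\int_\rho^\infty a\,u^\theta\le C\big(\Phi(\rho)^{1-\theta}+e^{-\delta\rho}\big).
\end{equation}
Since $|s'|\le ag$, the curve $s$ has finite length. Its limit $s_*$ lies in $\Omega$ by Proposition~\ref{prop:weak}. Finally, $\int^\infty a|\nabla W(s)|<\infty$ and $\int^\infty a=\infty$, so $\nabla W(s_*)=0$.
\end{proof}

\subsection{Step Sizes and Physical Time}
Put $\tau=T-t$ if $\sigma=-1$, and $\tau=t$ if $\sigma=1$. The asymptotics of the step size determine $r$ as a function of $\tau$.

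\begin{corollary}\label{cor:time}
Under Assumption~\ref{ass}, $T<\infty$ if $\sigma=-1$, and $T=\infty$ if $\sigma=1$.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item If $\alpha>0$, there is a central configuration $b$ with $\nabla U(b)=-\gamma(1-\gamma)b$ such that
\[
x=\tau^\gamma(b+o(1)),\qquad \dot x=\sigma\gamma\tau^{\gamma-1}(b+o(1)).
\]
\item If $\alpha=0$, then, with $\ell=\sqrt{2M\log(1/\tau)}$,
\[
x=\tau\ell\,(s_*+o(1)),\qquad\dot x=-\ell\,(s_*+o(1)).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We have $\frac{d}{dt}r^{1/\gamma}=\sigma\sqrt\kappa/\gamma\to\sigma\sqrt{2W_*}/\gamma$. This gives the claims on $T$, as well as $r\sim\lambda\tau^\gamma$ and $|\dot r|\sim\gamma\lambda\tau^{\gamma-1}$, where $\lambda^{2+\alpha}=2W_*/\gamma^2$. Put $b=\lambda s_*$. The formulas for $x$ and $\dot x$ follow from $x=rs$, $\dot x=|\dot r|(\sigma s+p)$, and $p\to0$. Since $\nabla U(s_*)=-\alpha W_*s_*$, we get $\nabla U(b)=-\frac12\alpha\gamma^2b=-\gamma(1-\gamma)b$.

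(b) Here $\dot r^2=\kappa\sim2M\log(1/r)$. Integrating $dt=-dr/\sqrt\kappa$ shows that $T<\infty$ and $\tau\sim r/\sqrt{2M\log(1/r)}$. Thus $\log\tau\sim\log r$, $r\sim\tau\ell$, and $|\dot r|\sim\ell$. We conclude as in (a).
\end{proof}

\subsection{Convergence Rate}
The rate is governed by the sum of the step sizes. This sum grows like $|\log\tau|$ if $\alpha>0$, but only like $\log|\log\tau|$ if $\alpha=0$.

\begin{theorem}\label{thm:rate}
Let Assumption~\ref{ass} hold and let $\theta\in[\frac12,1)$ be a {\L}ojasiewicz exponent of $W$ at $s_*$. Put $L=|\log\tau|$ if $\alpha>0$, and $L=\log|\log\tau|$ if $\alpha=0$. Then there is $c>0$ such that
\[
|s-s_*|=\begin{cases}O(e^{-cL})&\text{if }\theta=\frac12,\\[2pt]
O\big(L^{-\frac{1-\theta}{2\theta-1}}\big)&\text{if }\theta\in(\frac12,1).\end{cases}
\]
\end{theorem}

\begin{proof}
Since $s\to s_*$, the estimates \eqref{eq:split} and \eqref{eq:tail} hold with this $\theta$ for large $\rho$. Fix a large $\rho_0$ and put $A(\rho)=\int_{\rho_0}^\rho a$. By Proposition~\ref{prop:weak} and Corollary~\ref{cor:time}, $A/L$ tends to a positive constant, and $A\le C\rho$.

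Inequality \eqref{eq:split} gives $g^2\ge c\Phi^{2\theta}-u^{2\theta}$. Inserting this into \eqref{eq:mono}, we find $c_2,C_2,\delta_2>0$ with
\[
\frac{d\Phi}{dA}\le-c_2\Phi^{2\theta}+C_2e^{-\delta_2A}.
\]

\textbf{Case 1:} $\theta=\frac12$. Gronwall's inequality gives $\Phi=O(e^{-cA})$.

\textbf{Case 2:} $\theta>\frac12$. Let $\Psi=\Lambda A^{-1/(2\theta-1)}$. If $\Lambda$ is large, then $\Psi\ge\Phi$ at $A=1$, and for all $A\ge1$,
\[
\frac{d\Psi}{dA}+c_2\Psi^{2\theta}=\Big(c_2\Lambda^{2\theta}-\frac{\Lambda}{2\theta-1}\Big)A^{-\frac{2\theta}{2\theta-1}}\ge C_2e^{-\delta_2A}.
\]
The comparison principle gives $\Phi\le\Psi$ for $A\ge1$.

In both cases the assertion follows from $|s-s_*|\le\int_\rho^\infty ag$ and \eqref{eq:tail}.
\end{proof}

\section{Collisions and Escapes}\label{sec:appl}
It remains to verify Assumption~\ref{ass} for solutions of \eqref{eq:nbody}.

\subsection{Collisions}
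For $\alpha>2$ we need an a priori bound on the potential. It is proved in Appendix~\ref{app:strong}.

\begin{lemma}\label{lem:strong}
If $\alpha>2$ and a solution of \eqref{eq:nbody} ends in a collision at time $T$, then $V(q(t))=O((T-t)^{-\alpha\gamma})$.
\end{lemma}

\begin{theorem}\label{thm:collision}
Let $\alpha\ge0$, $\alpha\ne2$, and let $N$, $d$, and the positive masses be arbitrary. Suppose that a solution of \eqref{eq:nbody} ends in a collision at time $T$, and let $\mathcal C$ be a cluster of at least two bodies.

Then the normalized configuration of $\mathcal C$ has finite length on $[0,T)$ and converges to a central configuration. For distinct $i,j\in\mathcal C$, the unit vector $(q_i-q_j)/|q_i-q_j|$ also traces a curve of finite length. The conclusions of Corollary~\ref{cor:time} and Theorem~\ref{thm:rate} hold, and in the former, $x_i$ and $\dot x_i$ may be replaced by $q_i-q_i^*$ and $\dot q_i$.
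\end{theorem}

\begin{proof}
Distances between different clusters have positive limits. Hence, for each cluster, the external accelerations $f_i$, the forcing $P$, and the velocity $\dot c$ are bounded. We claim that the internal energy $h$ of $\mathcal C$ converges and that $\dot r<0$ near $T$.

\textbf{Case 1:} $0\le\alpha<2$. Index by $k$ the clusters with at least two bodies. The total energy is conserved. It differs from $\sum_kh_k$ by the kinetic energies of the centers of all clusters and by the potential between clusters, and these are bounded. So $\sum_kh_k$ is bounded. Put $J=\sum_kr_k^2$ and $K=\sum_k|\dot x_k|^2$. Each $U_k$ tends to $+\infty$, so $K\to\infty$. Summing \eqref{eq:LJ} over $k$ gives
\[
\tfrac12\ddot J=\big(1-\tfrac\alpha2\big)K+O(1)\to\infty .
\]
Thus $J$ is convex near $T$. It is positive and tends to zero, so $\dot J<0$ there. Hence $\dot J$ increases to a finite limit, and $\int^TK\,dt<\infty$. Since $|\dot h|\le C\sqrt K$, the energy $h$ converges. Now $|\dot x|^2=2(h+U)\to\infty$, and \eqref{eq:LJ} shows that $r^2$ is convex near $T$. It is positive and tends to zero, so $\dot r<0$.

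\textbf{Case 2:} $\alpha>2$. Lemma~\ref{lem:strong} and conservation of energy give $|\dot x|\le C(T-t)^{\gamma-1}$, because $\alpha\gamma/2=1-\gamma$. Hence $\dot h$ is integrable and $r\le C(T-t)^\gamma$. It follows that $h$ converges and that $\kappa\le r^\alpha|\dot x|^2$ is bounded. By \eqref{eq:LJ}, $r^2$ is concave near $T$. It is positive and tends to zero, so its derivative is negative at some time close to $T$ and remains negative afterwards.

In both cases (A.1) holds with $\sigma=-1$ on some interval $[t_0,T)$. Since $P$ is bounded and $r=e^{-\rho}$, (A.2) holds. Convergence of $h$ gives (A.4) and the first part of (A.3). The inequality $\mu>0$ occurs only in Case 2, where $\kappa$ is bounded. So all results of Section~\ref{sec:analysis} apply.

The vector $(q_i-q_j)/|q_i-q_j|$ equals $(s_i-s_j)/|s_i-s_j|$. This is a Lipschitz function of $s$ on compact subsets of $\Omega$, so it has finite length too. Finally, $\dot c=O(1)$ and $c-q_i^*=O(T-t)$, and these terms are absorbed by the remainders in Corollary~\ref{cor:time}.
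\end{proof}

\subsection{Parabolic Escapes}
Part (b) of the next theorem allows the escaping objects to be compound, for example binary stars.

\begin{theorem}\label{thm:escape}
Let $\alpha>0$, $\alpha\ne2$, and consider a solution of \eqref{eq:nbody} on $[0,\infty)$. Suppose that one of the following holds as $t\to\infty$, with constants $c_0,\varepsilon>0$.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item $x$ is the relative configuration of a set $\mathcal C$ of at least two bodies. Their mutual distances tend to infinity and are $O(t^\gamma)$. Their distances to all other bodies are at least $c_0t$.
\item $x$ is the relative configuration of the centers of mass of two or more disjoint groups of bodies, each center carrying the mass of its group. Each group has diameter $O(t^{\gamma-\varepsilon})$. The distances between the centers lie in $[c_0t^\gamma,t^\gamma/c_0]$. All other bodies are at distance at least $c_0t^{\gamma+\varepsilon}$ from these groups.
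\end{enumerate}
Then $x/|x|$ has finite length and converges to a central configuration. The conclusions of Corollary~\ref{cor:time}\textup{(a)} and Theorem~\ref{thm:rate} hold with $\sigma=1$.
\end{theorem}

\begin{proof}
We use $\gamma(2+\alpha)=2$ repeatedly. In both cases $x$ solves \eqref{eq:pert}, $r\to\infty$, and $r=O(t^\gamma)$. We first find $\nu>0$ with
\begin{equation}\label{eq:small}
r^\alpha|h|+r^{1+\alpha}|P|=O(t^{-\nu}).
\end{equation}

(a) The mean value theorem gives $f_i-f_j=O(t^{\gamma-\alpha-2})$ for $i,j\in\mathcal C$. Hence $P=O(t^{\gamma-\alpha-2})$, which is integrable. Since $U\to0$, we have $|\dot h|\le C|P|(1+|h|)$. By Gronwall's inequality, $h$ is bounded, and so $h=h_\infty+O(t^{\gamma-\alpha-1})$ for some $h_\infty$. We have $h_\infty=\lim\frac12|\dot x|^2\ge0$. If $h_\infty$ were positive, \eqref{eq:LJ} would give $r\ge ct$, contradicting $\gamma<1$. So $h_\infty=0$. Therefore $r^\alpha h=O(t^{-(1+\alpha)(1-\gamma)})$ and $r^{1+\alpha}|P|=O(t^{-\alpha})$.

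(b) Replacing each group by a point mass at its center changes the accelerations of the centers by $O(t^{\gamma-\varepsilon}\,t^{-\gamma(2+\alpha)})$. The other bodies contribute $O(t^{-(\gamma+\varepsilon)(1+\alpha)})$. Thus $P=O(t^{\gamma-2-\varepsilon})$ and $\ddot x=O(t^{\gamma-2})$. It follows that $\dot x$ converges. Its limit is zero because $x=o(t)$, so $\dot x=O(t^{\gamma-1})$. Then $h\to0$ and $\dot h=O(t^{2\gamma-3-\varepsilon})$, which gives $h=O(t^{2\gamma-2-\varepsilon})$. This proves \eqref{eq:small} with $\nu=\varepsilon$.

By \eqref{eq:LJ} and \eqref{eq:small},
\[
\frac{r^\alpha}2\,\frac{d^2}{dt^2}r^2=(2-\alpha)W(s)+o(1).
\]
Since $\min W>0$, the function $r^2$ is eventually convex or eventually concave. It tends to infinity, so $\dot r>0$ eventually, and (A.1) holds with $\sigma=1$. From $r=O(t^\gamma)$ we get $t^{-\nu}=O(e^{-\nu\rho/\gamma})$. This gives (A.2) and the first part of (A.3). Finally, $\frac{d}{dt}r^{1/\gamma}=\sqrt\kappa/\gamma$ and $r^{1/\gamma}=O(t)$, so $\liminf\kappa<\infty$. The results of Section~\ref{sec:analysis} apply.
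\end{proof}

We combine this with the following theorem of Marchal and Saari \cite{MS}. If a solution of the Newtonian problem in $\R^3$ exists on $[0,\infty)$ and $|q(t)|=O(t)$, then there are vectors $A_i$ with $q_i(t)=A_it+O(t^{2/3})$.

\begin{corollary}\label{cor:expansive}
Let $\alpha=1$ and $d=3$. If all mutual distances of a solution on $[0,\infty)$ tend to infinity, then there are $A_i,B_i\in\R^3$ with
\[
q_i(t)=A_it+B_it^{2/3}+o(t^{2/3}).
\]
If a maximal set of bodies with the same $A_i$ has at least two members, their $B_i$ form a central configuration. If it has one member, its $B_i$ is zero.
\end{corollary}

\begin{proof}
Since $V\to0$, the velocities are bounded and the theorem of Marchal and Saari applies. Let $\mathcal C$ be a maximal set of bodies sharing one value $A$ of $A_i$. Its center satisfies $\ddot c=O(t^{-2})$, and hence $c=At+O(\log t)$. If $\mathcal C$ has at least two members, it satisfies Theorem~\ref{thm:escape}(a), and we take $B_i=b_i$.
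\end{proof}

\subsection{The Exponent $\alpha=2$}
The classical logarithmic spirals show that this exponent must be excluded. Take two bodies in the plane, identified with $\mathbb C$. Their relative position $z$ solves $\ddot z=-2(m_1+m_2)z/|z|^4$. For every real $\beta\ne0$, the function
\[
z=\lambda\,\tau^{1/2+i\beta},\qquad \lambda^4=\frac{2(m_1+m_2)}{1/4+\beta^2},\quad\lambda>0,
\]
is a solution. With $\tau=T-t$ it ends in a collision, and with $\tau=t+1$ it escapes with $|z|\sim\lambda t^{1/2}$. In both cases $z/|z|$ turns infinitely many times. Thus, among the potentials \eqref{eq:nbody}, a collision with infinite spin exists if and only if $\alpha=2$. This is exactly the exponent for which the friction $\mu$ in \eqref{eq:shape} vanishes.

\section{Conclusion}
For every force law in \eqref{eq:nbody} except $\alpha=2$, a colliding cluster has a single limiting shape and orientation. For $\alpha>0$, $\alpha\ne2$, the same holds for a parabolic cluster. The proofs do not depend on whether central configurations are finite in number or isolated, and they do not decide those questions. They also do not cover noncollision singularities or oscillatory motions. The rates involve the {\L}ojasiewicz exponent of the limit, which we have not estimated in terms of $N$ and $d$.

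\appendix
\section{Proof of Lemma~\ref{lem:uniform}}\label{app:uniform}
Cover the compact set $K\cap\{W=W_*\}$ by finitely many open neighborhoods given by Theorem~\ref{thm:loj}. Let $\theta$ and $C$ be the largest of their exponents and constants; if the set is empty, any choice will do. On the compact part of $K$ outside these neighborhoods, $|W-W_*|$ is bounded below by some $\eta\in(0,1]$. Every $s\in K$ with $|W(s)-W_*|<\eta$ therefore lies in one of the neighborhoods. Since $|W(s)-W_*|<1$, enlarging the exponent to $\theta$ preserves the inequality there. \qed

\section{Proof of Lemma~\ref{lem:strong}}\label{app:strong}
We use a rescaling argument of the type familiar from blow-up problems; compare \cite{PQS}. We have $V(q(t))\to\infty$ as $t\to T$. For large $j$, let $t_j$ be the first time at which $V=2^j$. Then $t_j\to T$. Put $\lambda_j=2^{-j/\alpha}$. We claim that
\begin{equation}\label{eq:doubling}
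t_{j+1}-t_j\le C\lambda_j^{1/\gamma}.
\end{equation}

Suppose not. Along a subsequence, $(t_{j+1}-t_j)\lambda_j^{-1/\gamma}\to\infty$. The functions
\[
q^j(v)=\lambda_j^{-1}\,q\big(t_j+\lambda_j^{1/\gamma}v\big),\qquad 0\le t_j+\lambda_j^{1/\gamma}v\le t_{j+1},
\]
solve \eqref{eq:nbody} on intervals that exhaust $\R$. They satisfy $V(q^j)\le2$ and $V(q^j(0))=1$. Their total energies are $2^{-j}$ times that of $q$, and so tend to zero. Consequently, their mutual distances are bounded away from zero, and their velocities and accelerations are bounded.

Pass to a further subsequence along which each difference $q_i^j(0)-q_k^j(0)$ either converges or tends to infinity in norm. This divides the bodies into groups. Since the velocities are bounded, distances between different groups tend to infinity locally uniformly in $v$. Translate each group so that one of its bodies is at the origin when $v=0$. By the Arzel\`a--Ascoli theorem, each group then converges along a subsequence, locally in $C^1$, to a collision-free solution of its own isolated problem on all of $\R$.

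The total energies $h_G$ of these limit solutions add up to zero. Some group has at least two bodies, because $V(q^j(0))=1$. Single bodies have nonnegative energy. Hence there is a group $G$ with at least two bodies and $h_G\le0$. Let $V_G$ be its potential and $I=\sum_{i\in G}m_i|q_i|^2$ its moment of inertia. Then
\[
\frac{d^2I}{dv^2}=4h_G-2(\alpha-2)V_G<0\qquad\text{on }\R .
\]
A nonnegative function on $\R$ cannot be strictly concave. This contradiction proves \eqref{eq:doubling}.

Summing \eqref{eq:doubling} gives $T-t_j\le C\,2^{-j/(\alpha\gamma)}$. For $t\in[t_j,t_{j+1}]$ we conclude that
\[
V(q(t))\le2^{j+1}\le C(T-t_j)^{-\alpha\gamma}\le C(T-t)^{-\alpha\gamma}. \tag*{\qedsymbol}
\]

\begin{thebibliography}{99}\small
\bibitem{AMA} P.-A. Absil, R. Mahony, and B. Andrews, \emph{Convergence of the iterates of descent methods for analytic cost functions}, SIAM J. Optim., 16 (2005), pp.~531--547.
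\bibitem{BFT} V. Barutello, D. L. Ferrario, and S. Terracini, \emph{On the singularities of generalized solutions to $n$-body-type problems}, Int. Math. Res. Not., 2008.
\bibitem{Chazy} J. Chazy, \emph{Sur certaines trajectoires du probl\`eme des $n$ corps}, Bull. Astron., 35 (1918), pp.~321--389.
\bibitem{CJ} R. Chill and M. A. Jendoubi, \emph{Convergence to steady states in asymptotically autonomous semilinear evolution equations}, Nonlinear Anal., 53 (2003), pp.~1017--1039.
\bibitem{FT} D. L. Ferrario and S. Terracini, \emph{On the existence of collisionless equivariant minimizers for the classical $n$-body problem}, Invent. Math., 155 (2004), pp.~305--362.
\bibitem{GSZ} A. Gierzkiewicz, R. G. Schaefer, and P. Zgliczy\'nski, \emph{No infinite spin for partial collisions converging to isolated central configurations on the plane}, preprint, 2024.
\bibitem{HJ} A. Haraux and M. A. Jendoubi, \emph{Convergence of solutions of second-order gradient-like systems with analytic nonlinearities}, J. Differential Equations, 144 (1998), pp.~313--320.
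\bibitem{HT} S.-Z. Huang and P. Tak\'a\v{c}, \emph{Convergence in gradient-like systems which are asymptotically autonomous and analytic}, Nonlinear Anal., 46 (2001), pp.~675--698.
\bibitem{LMQ} X. Li, A. Milzarek, and J. Qiu, \emph{Convergence of random reshuffling under the Kurdyka--{\L}ojasiewicz inequality}, SIAM J. Optim., 33 (2023); arXiv:2110.04926.
\bibitem{Loj} S. {\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES lecture notes, 1965.
\bibitem{MS} C. Marchal and D. G. Saari, \emph{On the final evolution of the $n$-body problem}, J. Differential Equations, 20 (1976), pp.~150--186.
\bibitem{McGehee} R. McGehee, \emph{Triple collision in the collinear three-body problem}, Invent. Math., 27 (1974), pp.~191--227.
\bibitem{MM} R. Moeckel and R. Montgomery, \emph{No infinite spin for planar total collision}, J. Amer. Math. Soc., 38 (2025).
\bibitem{PZ} G. Pinzari and P. Zgliczy\'nski, \emph{No infinite spin for total collisions in the spatial $N$-body problem}, preprint.
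\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner, and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J., 139 (2007), pp.~555--579.
\bibitem{Saari} D. G. Saari, \emph{The manifold structure for collision and for hyperbolic-parabolic orbits in the $n$-body problem}, J. Differential Equations, 55 (1984), pp.~300--329.
\bibitem{Smale} S. Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer, 20 (1998), no.~2, pp.~7--15.
\bibitem{Sperling} H. J. Sperling, \emph{On the real singularities of the $N$-body problem}, J. Reine Angew. Math., 245 (1970), pp.~15--40.
\bibitem{WY} Z. Wang and G. Yu, \emph{The problem of infinite spin for parabolic and collision solutions in the planar $n$-body problem}, preprint, 2025.
\bibitem{Wintner} A. Wintner, \emph{The Analytical Foundations of Celestial Mechanics}, Princeton University Press, 1941.
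\bibitem{Yu} X. Yu, \emph{On the problem of infinite spin in total collisions of the planar $N$-body problem}, preprint, 2019.
\end{thebibliography}
\end{document}
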